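# The vanishing problem for singular ideals of étale groupoid C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the singular ideal of a non-Hausdorff étale groupoid C\*-algebra vanishes, with no assumption on the isotropy groups and allowing an arbitrary twist. This answers a problem of Exel and Pitts. Without a twist, the criterion is a linear-algebra condition on finite subgroups of the isotropy groups. We also construct a minimal effective ample groupoid whose Steinberg algebra is simple over every field but whose reduced C\*-algebra is not simple. In contrast, simplicity of the complex Steinberg algebra and of the reduced C\*-algebra are equivalent for every countable self-similar group over a finite alphabet. The main tool is a local finiteness theorem for invariant random subgroups.

## 1. Introduction

Throughout, $G$ is an étale groupoid with locally compact Hausdorff unit space $G^0$, covered by countably many open bisections, and $\mathcal L$ is a Fell line bundle over $G$. The *singular ideal* $J\subseteq C_r^*(G,\mathcal L)$ consists of the elements that vanish on a dense subset of $G$.

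A unit $y$ is *Hausdorff* if no net of units converging to $y$ has a second limit in $G$. The set $C$ of Hausdorff units is invariant and dense, and $J$ is the common kernel of the regular representations at the points of $C$ [KM, Lemma 7.15, Proposition 7.18]. If $G$ is second countable and topologically free, $J$ is the gray ideal of Exel and Pitts [EP, §19].

We address two problems.

1. Find necessary and sufficient conditions on $(G,\mathcal L)$ for $J=0$. Exel and Pitts call this "one of the most pressing unsolved problems" on non-Hausdorff groupoids, and show that the answer depends on $\mathcal L$ [EP, §27].
2. If $G$ is ample and $J$ meets the Steinberg algebra $\mathbb CG$ trivially, must $J=0$, at least when $G$ is minimal and effective? This was asked in [CEPSS] and is listed as open in [MS] and [AS].

### Previous results

For a unit $x$, choose an open bisection $U_g\ni g$ for each $g$ in the isotropy group $G_x^x$. Following Hume [H], let $\mathcal X(x)$ be the set of subgroups
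$$H_{\mathcal U}=\{g\in G_x^x:U_g\cap C\in\mathcal U\},$$
where $\mathcal U$ runs over the ultrafilters on $C$ converging to $x$. This is a closed, conjugation-invariant set of subgroups.

The following results all concern trivial $\mathcal L$.

- Problem 1 was solved for torsion-free isotropy in [NS], and under a finiteness condition on the non-Hausdorffness in [BGHL].
- Hume [H] proved that for *amenable* isotropy, $J=0$ is equivalent to condition (a) below. For general $G$ he gave an analytic criterion involving representations of $G$ at nearby units.
- The recent preprint [Q] gives a groupoid-theoretic criterion, again for amenable isotropy.
- Problem 2 has a positive answer for contracting self-similar groups [GNSV], for Katsura groupoids [AS], and for several classes of isotropy groups [BGHL, H, GH]. However, $J\cap\mathbb CG$ need not be dense in $J$ [MS].

### New results

Fix $x$ and put $\Gamma=G_x^x$ and $\mathcal X=\mathcal X(x)$. For finite $F\subseteq\Gamma$, let $\mathcal K_F$ be the set of *finite* groups among the $\langle H\cap F\rangle$, $H\in\mathcal X$. The sets $H\cap F$ record which of the finitely many bisections $U_g$, $g\in F$, pass through a generic unit near $x$.

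**Theorem A.** *Let $\mathcal L$ be trivial. For each unit $x$ the following are equivalent, and $J=0$ if and only if they hold at every unit.*

- **(a)** *$\lambda_\Gamma$ is weakly contained in $\bigoplus_{H\in\mathcal X}\lambda_{\Gamma/H}$.*
- **(b)** *For each finite $F\subseteq \Gamma$, the indicator functions of left cosets of members of $\mathcal K_F$ span a dense subspace of $\ell^2\Gamma$.*
- **(c)** *For each finite $F\subseteq\Gamma$ there is a finite subgroup $K\le\Gamma$ such that the functions $1_{kM}$, with $k\in K$, $M\in\mathcal K_F$ and $M\le K$, span $\mathbb CK$.*
- **(d)** *There is a locally finite subgroup $L\le\Gamma$ such that every irreducible representation of every finite $K\le L$ has a nonzero vector fixed by $H\cap K$, for some $H\in\mathcal X$ with $H\le L$.*

For general $\mathcal L$, the unit vectors of $\mathcal L|_\Gamma$ form a central extension $\mathbb T\to\Sigma\to\Gamma$, whose quotient map we write as $u\mapsto\bar u$. Now $\mathcal X(x)$ becomes a compact set of subgroups $H\le\Sigma$ with $H\cap\mathbb T=1$ (see §4).

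An *$H$-function* is a map $v:\Sigma\to\mathbb C$ with $v(zuh)=z^{-1}v(u)$ for $z\in\mathbb T$ and $h\in H$. Let $\pi_H$ be left translation on the $H$-functions that are square-summable over $\Gamma/\bar H$. Then $\lambda=\pi_{\{1\}}$ is the twisted regular representation.

**Theorem B.** *Let $\mathcal L$ be arbitrary. For each unit $x$ the following are equivalent, and $J=0$ if and only if they hold at every unit.*

- **(a)** *$\lambda$ is weakly contained in $\bigoplus_{H\in\mathcal X}\pi_H$.*
- **(e)** *There is an amenable subgroup $A\le\Gamma$ with the following property. Whenever $s_1,\dots,s_m\in\Sigma$ lie over distinct elements of $A$, there are finitely many $H_j\in\mathcal X$ with $\bar H_j\le A$, and $H_j$-functions $v_j$, such that the matrix $(v_j(s_i))_{i,j}$ has orthonormal rows.*

Combining this with [EP, §§12, 17, 19] answers the problem of Exel and Pitts. For second countable $G$, *the inclusion $C_0(G^0)\subseteq C_r^*(G,\mathcal L)$ is weak Cartan if and only if $G$ is topologically free and (e) holds at every unit.*

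**Theorem C.** *Let $\mathcal L$ be trivial.*

1. *There is a second countable, minimal, effective ample groupoid whose Steinberg algebra is simple over every field but whose reduced C\*-algebra is not simple.*
2. *For the groupoid $G$ of any countable self-similar group over a finite alphabet, $\mathbb CG$ is simple if and only if $C_r^*(G)$ is simple.*
3. *If $G$ has amenable isotropy and $J\ne0$, then $J\cap\mathscr C_c(G)\neq0$, and $J\cap\mathbb CG\ne0$ if $G$ is ample.*

Theorem A rests on the following result. We use the convention $1/\infty=0$.

**Theorem D.** *Let $\Gamma$ be a countable amenable group, and let $\mu$ be a conjugation-invariant probability measure on its space of subgroups $\mathrm{Sub}(\Gamma)$. Suppose that*
$$\mu\{H:H\supseteq K\}\le 1/|K|\quad\text{for every finitely generated }K\le\Gamma.\tag{1}$$
*Then the elements $y$ with $\mu\{H:y\in H\}>0$ generate a locally finite group.*

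I have seen only excerpts of [Q]. I therefore claim no priority for untwisted statements restricted to amenable isotropy, including C(3). The results of [Q] on quasi-regular representations may also overlap with the group-theoretic statements here. No result of [Q] is used.

## 2. Proof of Theorem D

We use Dicman's lemma: a finite conjugation-invariant set of torsion elements generates a finite group. The *FC-centre* of a group is the subgroup of elements with finitely many conjugates.

Write $g^w=wgw^{-1}$ and $S_K=\{H:H\supseteq K\}$, and let $e_g\in L^2(\mu)$ be the indicator of $\{H:g\in H\}$. Thus $w\cdot e_g=e_{g^w}$. By (1), almost every $H$ is locally finite.

**Lemma 2.1.** *Let $p$ be an ultrafilter on $\Gamma$, let $f$ be the weak limit of $e_c$ along $p$, and define the subgroup*
$$Z=\{g\in\Gamma: c\mapsto g^c\text{ is constant on some member of }p\}.$$
*Then $[H:H\cap Z]<\infty$ for almost every $H$ with $f(H)>0$.*

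*Proof.* Let $K$ be a finite subgroup, and let $g_1,\dots,g_d$ represent $K/(K\cap Z)$. Let $K_1\supseteq K$ be a finite subgroup. For $i\ne j$ we have $g_i^{-1}g_j\notin Z$, so $(g_i^{-1}g_j)^c\notin K_1$ for $p$-almost all $c$. Hence
$$|\langle K_1,c\rangle|\ge d\,|K_1|\quad\text{for $p$-almost all }c.$$

We claim that $\int_{S_{K_1}}f^n\,d\mu\le d^{-n}/|K_1|$ for all $n\geq 0$ and all finitely generated $K_1\supseteq K$. The cases $n=0$ and $|K_1|=\infty$ follow from (1). The inductive step is
$$\int_{S_{K_1}}f^{n+1}d\mu=\lim_{c\to p}\int_{S_{\langle K_1,c\rangle}}f^n\,d\mu\le \frac{d^{-n}}{d\,|K_1|}.$$
Letting $n\to\infty$ gives $f\le1/d$ almost everywhere on $S_K$.

There are countably many $K$, and a locally finite $H$ with $[H:H\cap Z]=\infty$ contains finite subgroups with arbitrarily large $d$. The lemma follows. ∎

**Lemma 2.2.** *Let $\Lambda$ be a group with a two-sided invariant mean, to which "almost all" refers. Let $y\in\Lambda$ have finite order $n$ and normal closure $N$. Suppose that $Z\le\Lambda$, that $F\subseteq\Lambda$ is finite, and that $y^w\in ZF$ for almost all $w$. Then for each finitely generated $N_0\le N$ there is $w$ with $[N_0^w:N_0^w\cap Z]<\infty$.*

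*Proof.* We may assume $1\in F$. Let $\mathcal C$ be the conjugacy class of $y$. By invariance of the mean, for each $t\in\Lambda$ and $c\in\mathcal C$,
$$tc^w\in ZFt\quad\text{for almost all }w.\tag{2}$$

Call $c\in\mathcal C$ *good* if $tc\in ZFt$ for all $t\in F^n$. Its *type* is the map $t\mapsto Ztc$ on $F^n$. The number of types is bounded by some finite $T$. If $c_1,\dots,c_n$ are good and of the same type, induction on $j\le n$ gives $Zc_1\cdots c_j=Zc_1^j=Zt_j$ with $t_j\in F^j$. In particular $c_1\cdots c_n\in Z$.

Put $R=nT$. We claim that each $g\in N$ satisfies $g^w\in ZF^R$ for almost all $w$. Write $g=c_1\cdots c_\ell$ with $c_i\in\mathcal C$, and induct on $\ell$. For $\ell\le R$ the claim follows from (2).

Let $\ell>R$. For each $n$-element set $I$ of indices, moving those letters to the front gives
$$g=\Big(\prod_{i\in I}c_i\Big)g_I,$$
where $g_I$ is a product of $\ell-n$ elements of $\mathcal C$. For almost all $w$, every $c_i^w$ is good and every $g_I^w$ lies in $ZF^R$. For such a $w$, choose $I$ so that the $c_i^w$, $i\in I$, have the same type. Then $Zg^w=Zg_I^w$, which proves the claim.

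Let $D=|F^R|$, and apply the claim to the ball of radius $D$ in $N_0$. For some $w$, this ball moves the coset $Zw$ to at most $D$ cosets. A connected graph with more than $D$ vertices has more than $D$ vertices in every ball of radius $D$. So the $N_0$-orbit of $Zw$ is finite. ∎

A group is *just infinite* if it is infinite and all its proper quotients are finite. Every infinite finitely generated group has a just infinite quotient. The next lemma belongs to Wilson's theory of these groups; we include a proof.

**Lemma 2.3.** *Let $Q$ be finitely generated, just infinite and not virtually abelian. If $M\le Q$ has a normalizer of finite index, then $M$ is finitely generated and has trivial FC-centre.*

*Proof.* Let $Q_0\trianglelefteq Q$ have finite index and normalize $M$.

First suppose $1\ne M\le Q_0$. Let $B$ be minimal among the nontrivial intersections of the finitely many conjugates of $M$. Distinct conjugates of $B$ are normal in $Q_0$ and meet trivially, so they commute. Likewise, each conjugate of $B$ either lies in $M$ or centralizes $M$. The conjugates of $B$ generate a subgroup of finite index in $Q$, so $M$ cannot be abelian.

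Thus $Q_0$ has no nontrivial abelian normal subgroup. Hence $M\,C_{Q_0}(M)$ is a direct product. It has finite index, so $M$ is finitely generated. For general $M$, apply this to $M\cap Q_0$.

The FC-centre $\Delta$ of $M$ is normalized by $Q_0$, so it too is finitely generated. Its centre therefore has finite index in $\Delta$. That centre meets $Q_0$ trivially, so $\Delta$ is finite. By Dicman's lemma, $\Delta$ lies in a finite normal subgroup of $Q$, and so $\Delta=1$. ∎

*Proof of Theorem D.* The hypotheses pass to any subgroup, by intersecting $H$ with it. So assume that $\Gamma=\langle y_1,\dots,y_k\rangle$ with all $e_{y_i}\ne0$, and suppose that $\Gamma$ is infinite. By (1), each $y_i$ has finite order.

*Step 1: virtually abelian quotients of $\Gamma$ are finite.* In such a quotient the image of $H$ is almost surely finite, so its distribution is atomic. By invariance, each atom has finitely many conjugates. The image of $y_i$ belongs to an atom, so it has finitely many conjugates. Dicman's lemma shows that the quotient is finite.

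Amenable subgroups of $U(n)$ are virtually abelian, by the Tits alternative. So every finite-dimensional unitary representation of $\Gamma$ has finite image. Also, $\Gamma$ has a just infinite quotient $q:\Gamma\to Q$, and $Q$ is not virtually abelian. Fix a generator $y$ with $q(y)\neq1$, and put $\varepsilon=\int e_y\,d\mu>0$.

*Step 2: passing to a finite-index subgroup.* Let $P$ be the projection of $L^2(\mu)$ onto the closed span of its finite-dimensional subrepresentations. By Step 1, there is a finite-index $\Gamma_0\trianglelefteq\Gamma$ such that the projection $u$ of $e_y$ onto the $\Gamma_0$-fixed vectors satisfies $\|Pe_y-u\|<\varepsilon^2/4$.

Since $y$ fixes $e_y$, the group $\Lambda=\Gamma_0\langle y\rangle$ fixes $u$. Let $\mathcal C$ be the $\Lambda$-conjugacy class of $y$, and let $N=\langle\mathcal C\rangle$. Then
$$\langle u,e_c\rangle=\|u\|^2\ge\varepsilon^2\qquad(c\in\mathcal C).$$

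*Step 3: most conjugates of $y$ lie in finitely many cosets.* Let $p$ be any ultrafilter on $\mathcal C$, and take $f$ and $Z$ from Lemma 2.1. Then $\langle u,f\rangle\geq\varepsilon^2$. By that lemma there is a finite $F\subseteq\Gamma$ such that $v=f\cdot1_{\{H\subseteq ZF\}}$ satisfies $\|f-v\|<\varepsilon^2/4$. As $\|u\|,\|v\|\le1$, for $w\in\Lambda$ we obtain
$$\langle e_{y^w},v\rangle\ge\varepsilon^2/2-|\langle w(e_y-Pe_y),v\rangle|.$$

The representation of $\Lambda$ on $\ker P$ has no nonzero finite-dimensional subrepresentation. So the last term has mean zero for any invariant mean on $\Lambda$. Therefore $\langle e_{y^w},v\rangle>0$, and hence $y^w\in ZF$, for almost all $w\in\Lambda$. The set $ZF\cap\Lambda$ is a finite union of cosets of $Z\cap\Lambda$, so Lemma 2.2 applies.

*Step 4: the contradiction.* By Lemma 2.3 there is a finitely generated $N_0\le N$ with $q(N_0)=q(N)$. By Lemma 2.2, some $N_1=N_0^w\cap Z$ has finite index in $N_0^w$. So $N_1$ is finitely generated, and $q(N_1)$ has finite index in $q(N)$.

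By the definition of $Z$, all $c,c'$ in some member of $p$ conjugate the generators of $N_1$ in the same way. Then $q(c^{-1}c')$ centralizes $q(N_1)$. It thus lies in the FC-centre of $q(N)$, which is trivial. So $q$ is constant on a member of $p$.

Since $p$ was arbitrary, $q(\mathcal C)$ is finite. But then $q(y)\ne1$ lies in the FC-centre of $q(N)$, a contradiction. ∎

## 3. The group-theoretic part of Theorem A

In this section $\Gamma$ is any countable group. The next lemma removes the need for amenability. It uses the Furstenberg boundary in the spirit of [BKKO]; compare also [BDL].

**Lemma 3.1.** *Let $\mathcal S$ be a nonempty compact convex $\Gamma$-space. Let $\omega\mapsto\mu_\omega\in\mathrm{Prob}(\mathrm{Sub}(\Gamma))$ be continuous, affine and equivariant, with each $\operatorname{supp}\mu_\omega$ consisting of amenable groups. Then there are an amenable $A\le\Gamma$ and an $A$-fixed $\omega\in\mathcal S$ with $\operatorname{supp}\mu_\omega\subseteq\mathrm{Sub}(A)$.*

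*Proof.* Let $\partial$ be the Furstenberg boundary of $\Gamma$. The orbit closure of every probability measure on $\partial$ contains a point mass, and point stabilizers in $\partial$ are amenable [BKKO, Proposition 2.7].

Consider the probability measures $\eta$ on $\mathrm{Sub}(\Gamma)\times\partial$ satisfying
$$\int f(H)\big(b(gz)-b(z)\big)\,d\eta(H,z)=0\tag{3}$$
for all $g\in\Gamma$, all $b\in C(\partial)$, and all continuous $f$ supported in $\{H:g\in H\}$. They form a compact convex $\Gamma$-invariant set. This set contains $\delta_H\times\nu$ whenever $\nu$ is $H$-invariant. So its first marginals include $\delta_H$ for every amenable $H$, and hence include every $\mu_\omega$.

Fix $\omega$, and such an $\eta$ with first marginal $\mu_\omega$. Translate the pair $(\omega,\eta)$ along a net that sends the second marginal to a point mass $\delta_z$. A cluster point has the form $(\omega',\mu_{\omega'}\times\delta_z)$. By (3), $\mu_{\omega'}\{H:g\in H\}>0$ forces $gz=z$.

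Let $A$ be the stabilizer of $z$. The points of $\mathcal S$ whose measures are carried by $\mathrm{Sub}(A)$ form a nonempty compact convex $A$-invariant set. As $A$ is amenable, this set has a fixed point. ∎

**Proposition 3.2.** *For any closed invariant $\mathcal X\subseteq\mathrm{Sub}(\Gamma)$, conditions (b), (c) and (d) are equivalent, and they imply (a).*

*Proof.* **(b)⇒(d).** For $M\le\Gamma$, let $V_M\subseteq\ell^2\Gamma$ consist of the functions that are constant on left cosets of $M$. Its von Neumann dimension is $1/|M|$. Call $\mu\in\mathrm{Prob}(\mathcal X)$ *admissible* if
$$\mu(S_{M_1}\cup\dots\cup S_{M_r})\le\dim(V_{M_1}\vee\dots\vee V_{M_r})\tag{4}$$
for all finitely generated $M_1,\dots,M_r$. The sets $S_{M_j}$ are clopen, so the admissible measures form a compact convex invariant set.

To see that this set is nonempty, we use the greedy construction for submodular functions. Given a finite $F$, choose $H_1,\dots,H_n\in\mathcal X$ realizing all intersections $H\cap F$. Put $W_i=V_{\langle H_i\cap F\rangle}$ and
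$$m_i=\dim\bigvee_{j\le i}W_j-\dim\bigvee_{j<i}W_j=\dim W_i-\dim\Big(W_i\cap\bigvee_{j<i}W_j\Big).$$
By (b), $\mu_F=\sum m_i\delta_{H_i}$ is a probability measure. The last expression for $m_i$ can only increase if $j$ is restricted to a subset $I$. Summing over $i\in I$ gives
$$\sum_{i\in I}m_i\le\dim\bigvee_{i\in I}W_i.$$
If $F$ contains generators of each $M_j$, then $H_i\supseteq M_j$ implies $W_i\subseteq V_{M_j}$, so $\mu_F$ satisfies (4). Any cluster point of the $\mu_F$ is therefore admissible.

Admissible measures satisfy (1), so their supports consist of locally finite groups. Lemma 3.1 gives an amenable $A$ and an $A$-invariant admissible $\mu$ carried by $\mathrm{Sub}(A)$. By Theorem D, the members of $\operatorname{supp}\mu$ generate a locally finite group $L$.

For finite $K\le L$, apply (4) to the groups $H\cap K$ with $H\in\operatorname{supp}\mu$. The left side is $1$, so the cosets of these groups in $K$ span $\mathbb CK$. No irreducible representation of $K$ can then annihilate all the elements $1_{H\cap K}$. This is (d).

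**(d)⇒(c)⇒(b).** Take $K=\langle F\cap L\rangle$. The cosets in $K$ of the groups $H\cap K$, for $H\in\mathcal X$ with $H\le L$, span a two-sided ideal of $\mathbb CK$. By (d), this ideal is all of $\mathbb CK$. Each such coset is a union of cosets of $\langle H\cap F\rangle\le H\cap K$. This gives (c), and translating gives (b).

**(d)⇒(a).** For finite $K\le L$, the regular representation of $K$ embeds in a finite direct sum of spaces $\ell^2(KH/H)\subseteq\ell^2(\Gamma/H)$ with $H\in\mathcal X$ and $H\le L$. The image of $\delta_e$ defines a positive definite function on $\Gamma$ that equals $\delta_e$ on $K$ and vanishes off $L$. As $K$ increases to $L$, these functions converge pointwise to $\delta_e$. ∎

## 4. Localization at a unit, and the proof of Theorem A

Let $\mathcal L$ be arbitrary and fix a unit $x$. A *lift* of $u\in\Sigma$ is a compactly supported continuous section $n_u$ on an open bisection $U_u\ni\bar u$, with $n_u(\bar u)=u$ and $|n_u|=1$ near $\bar u$. Products and adjoints of lifts are lifts. If $n,n'$ both lift $u$, then $\|(n-n')a\|\to0$ as the support of $a\in C_c(G^0)$, $0\le a\le 1$, shrinks to $x$.

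For an ultrafilter $\mathcal U$ on $C$ converging to $x$, put $\varphi(u)=\lim_{\mathcal U}n_u(y)$. This is independent of the lift. It has modulus $1$ if $U_u\cap C\in\mathcal U$, and is $0$ otherwise. Moreover $\varphi(z)=z$ for $z\in\mathbb T$, and $\varphi(uv)=\varphi(u)\varphi(v)$ whenever $\varphi(v)\neq0$.

Hence $H=\varphi^{-1}(1)$ is a subgroup with $H\cap\mathbb T=1$, and $\varphi=\varphi_H$, where $\varphi_H(zh)=z$ and $\varphi_H=0$ off $\mathbb TH$. The GNS representation of $\varphi_H$ is $\pi_H$. We write $\tau=\varphi_{\{1\}}$.

Define $\mathcal X=\mathcal X(x)$ to be the set of these subgroups $H$, topologized by the functions $\chi_u(H)=\varphi_H(u)$. It is compact, being a continuous image of a compact set of ultrafilters. If $\theta_v$ is the partial homeomorphism given by $U_v$, then
$$(n_v^*n_un_v)(y)=n_u(\theta_vy)\quad\text{for units $y$ near }x.\tag{5}$$
So $\mathcal X$ is conjugation-invariant. For trivial $\mathcal L$ we recover the definition in §1.

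Let $\mathfrak A$ be the universal unital C\*-algebra generated by $C(\mathcal X)$ and a unitary representation of $\Sigma$ in which each $z\in\mathbb T$ acts as the scalar $z$, subject to
$$v^*\chi_uv=\chi_{v^{-1}uv},\qquad u\,|\chi_u|=\chi_u.\tag{6}$$
Let $\mathcal S$ be the set of states of $\mathfrak A$ that agree with $\tau$ on $\Sigma$. It is a compact convex $\Gamma$-space under conjugation. Finally, let $\mathrm{ev}_x$ be the state $f\mapsto f(x)$ of $C_r^*(G,\mathcal L)$.

**Lemma 4.1.** *Condition (a) implies $\mathrm{ev}_x(J)=0$, and $\mathrm{ev}_x(J)=0$ implies $\mathcal S\ne\emptyset$.*

*Proof.* Let $\rho$ be restriction from $\mathscr C_c(G,\mathcal L)$ to the twisted group algebra of $\Gamma$. If $\mathcal U$ defines $H$, then
$$\lim_{\mathcal U}f(y)=\varphi_H(\rho f).$$
Indeed, it suffices to consider $f$ supported on one bisection. If that bisection meets $\Gamma$, compare $f$ with a multiple of a lift. Otherwise, compactness of the support shows that $f$ vanishes at all units near $x$.

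Let $b=\sum c_uu$ satisfy $\varphi_H(b^*b)=1$, and put $\tilde b=\sum c_un_u$. Then $f\mapsto\lim_{\mathcal U}(\tilde b^*f\tilde b)(y)$ is a state of $C_r^*(G,\mathcal L)$ that annihilates $J$. On $\mathscr C_c(G,\mathcal L)$ it equals $\varphi_H(b^*\rho(f)b)$. Since $\mathrm{ev}_x=\tau\circ\rho$ there, (a) makes $\mathrm{ev}_x$ a weak\* limit of convex combinations of such states. So $\mathrm{ev}_x(J)=0$.

Now assume $\mathrm{ev}_x(J)=0$. The representation on $\mathcal H=\bigoplus_{y\in C}\ell^2(G_y,\mathcal L)$ has kernel $J$, so $\mathrm{ev}_x$ extends to a state of $B(\mathcal H)$. Let $(\mathcal E,\xi)$ be its GNS space and vector, and put
$$\mathcal E_x=\{\eta\in\mathcal E:a\eta=a(x)\eta\text{ for all }a\in C_0(G^0)\}.$$
Then $\xi\in\mathcal E_x$. The lifts preserve $\mathcal E_x$ and define a unitary representation of $\Sigma$ on it, independent of choices. We have $\langle u\xi,\xi\rangle=n_u(x)=\tau(u)$.

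The algebra $\ell^\infty(C)$ acts on $\mathcal H$ through the range map. It commutes with $C_0(G^0)$, so it acts on $\mathcal E_x$, where functions tending to $0$ at $x$ act as zero. The quotient by these functions is the algebra of continuous functions on the ultrafilters converging to $x$. It contains $C(\mathcal X)$, with $\chi_u$ represented by $n_u|_C$.

The first relation in (6) follows from (5). The second follows from the operator identity $n_u1_{U_u\cap C}=n_u|_C$ on $\mathcal H$. Thus $\xi$ defines an element of $\mathcal S$. ∎

*Proof of Theorem A.* By Proposition 3.2 and Lemma 4.1, it remains to show that $\mathcal S\ne\emptyset$ implies (b).

Work in the GNS representation of some $\omega\in\mathcal S$. The $\Gamma$-orbit of the cyclic vector spans a copy of $\ell^2\Gamma$, and the projection $P$ onto this copy commutes with $\Gamma$. For $E\subseteq F$, let $e_E\in C(\mathcal X)$ be the indicator of $\{H:H\cap F=E\}$. By (6), $ge_E=e_E$ for $g\in E$.

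So each $\eta\in\ell^2\Gamma$ equals $\sum_EPe_E\eta$, a sum of vectors each fixed by one of the groups $\langle H\cap F\rangle$. Infinite subgroups fix no nonzero vector of $\ell^2\Gamma$. Inversion exchanges right and left cosets, so (b) follows.

Thus (a)–(d) are all equivalent to $\mathrm{ev}_x(J)=0$. If this holds for every $x$, then each $f\in J$ has $(f^*f)|_{G^0}=0$, so $f=0$. The converse is trivial. ∎

## 5. Proof of Theorem B

By Lemma 4.1 and the last paragraph above, it suffices to prove that $\mathcal S\neq\emptyset$ implies (e), and that (e) implies (a).

**From $\mathcal S\ne\emptyset$ to (e).** For $\omega\in\mathcal S$, let $\mu_\omega$ be the image of the measure $\omega|_{C(\mathcal X)}$ under $H\mapsto\bar H$.

Suppose that $K\le\Gamma$ is finitely generated and $[K,K]$ is infinite. Let $e$ be the indicator of $\{H:\bar H\supseteq K\}$. By (6), $u\mapsto ue$ is a homomorphism from the preimage of $K$ in $\Sigma$ to an abelian group. So for every $n$ there are $u_1,\dots,u_n$, with distinct images in $\Gamma$, such that $u_ie=e$. Their average $b$ satisfies $e=beb^*\le bb^*$. Hence $\omega(e)\le\tau(bb^*)=1/n$, and so $\omega(e)=0$.

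It follows that $\operatorname{supp}\mu_\omega$ consists of groups whose finitely generated subgroups have finite commutator subgroups. Such groups are amenable. Lemma 3.1 gives an amenable $A$ and an $\omega\in\mathcal S$ whose measure on $\mathcal X$ is carried by $\mathcal Y=\{H:\bar H\le A\}$.

Given $s_1,\dots,s_m$ as in (e), define
$$m_{ik}(f)=\omega(s_kfs_i^{-1}),\qquad f\in C(\mathcal X).$$
This is a positive matrix-valued measure whose total mass is the identity matrix. It is carried by $\mathcal Y$, because $\mathcal Y$ is $A$-invariant. Let $T(H)$ be its density with respect to its trace.

If $s_i=s_lh$, then (6) gives $T(H)_{ik}=\overline{\varphi_H(h)}\,T(H)_{lk}$ for almost every $H$ with $\bar h\in\bar H$. So every vector in the range of $T(H)$ has the form $(v(s_i))_i$ for an $H$-function $v$.

The unit vectors of this form, as $H$ ranges over $\mathcal Y$, make up a compact set. The convex hull of the corresponding rank-one projections is therefore compact. It contains almost every $T(H)$, so it contains their average, which is $1/m$ times the identity. This is (e).

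**From (e) to (a).** Let $F\subseteq A$ be finite and nonempty, and choose $H_j$ and $v_j$ by (e) for representatives of $F$. For $c\in\Gamma/\bar H_j$, put $\alpha_j(c)=|c\cap F|/|F|$, and let $w_j=\sqrt{\alpha_j}\,v_j$. Then $\sum_j\|w_j\|^2=1$. For $u\in\Sigma$ with image $g$, set
$$\psi_F(u)=\sum_j\langle\pi_{H_j}(u)w_j,w_j\rangle=\sum_{j,c}\sqrt{\alpha_j(c)\alpha_j(g^{-1}c)}\;v_j(u^{-1}s_c)\overline{v_j(s_c)},$$
where $s_c\in\Sigma$ is any element over $c$. This vanishes if $g\notin A$.

Let $g\in A$. Replacing the square root by $\beta_j(c)=|c\cap F\cap gF|/|F|$ turns the sum into $\tau(u)|F\cap gF|/|F|$, by orthonormality. For $0\le\beta\le\min(\alpha,\alpha')$ we have
$$0\le\sqrt{\alpha\alpha'}-\beta\le\sqrt{\alpha(\alpha'-\beta)}+\sqrt{\alpha'(\alpha-\beta)}.$$
Also $\sum_j|v_j(s)|^2=1$ for $s$ over $F$. By Cauchy–Schwarz, the replacement therefore changes the sum by at most $2(|F\setminus gF|/|F|)^{1/2}$.

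So $\psi_F\to\tau$ along a Følner sequence of $A$, which proves (a). ∎

**Remark.** With a twist, $A$ cannot always be taken locally finite. Let $G$ be the group bundle over $[0,1]$ with fibre $\mathbb Z$ at $0$ and trivial fibres elsewhere. For continuous $h:(0,1]\to\mathbb T$, define $\mathcal L$ from $\mathbb C\times\mathbb Z\times[0,1]$ by identifying $(z,n,t)$ with $(zh(t)^n,0,t)$ for $t>0$. The representations $\pi_H$ at $0$ are the characters of $\mathbb Z$ given by the cluster values of $h$. So $J=0$ exactly when these values fill $\mathbb T$, although every $\bar H$ equals $\mathbb Z$.

## 6. Proof of Theorem C

We use two known facts about a second countable, minimal, effective ample groupoid. Its Steinberg algebra over a field is simple if and only if every nonzero element has support with nonempty interior [CEPSS, Theorem 3.14]. Its reduced C\*-algebra is simple if and only if $J=0$ [EP, §§19, 22].

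### 6.1. The counterexample

Let $\Gamma=\langle a,b,c\mid a^2,b^2,c^2\rangle$. We use the classical actions of a free product on labelled paths.

For a reduced word $w=s_\ell\cdots s_1$, let $\Gamma$ act on $\Omega_w=\{0,\dots,\ell\}$ as follows. A generator $s$ exchanges $i-1$ and $i$ whenever $s_i=s$, and fixes all other points. Then:

- (i) every point is fixed by at least one of $a,b,c$;
- (ii) $w$ is the only element of length at most $\ell$ that sends $0$ to $\ell$.

Put $A_n=\{o\}\sqcup\bigsqcup_{|w|\le n}\Omega_w$, $Y=\prod_{n\ge1}A_n$ and $x=(o,o,\dots)$. Let $\Gamma$ fix $x$, and let it act on any other point by acting on its first coordinate different from $o$. This is an action by homeomorphisms.

Let $G$ be the groupoid of germs generated by this action and by all replacements of one prefix by another of the same length. It is second countable, ample, minimal and effective.

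Near any $y\ne x$, each element of $\Gamma$ agrees with a prefix replacement. So the isotropy is trivial off the orbit of $x$, and those units are Hausdorff. The isotropy group at $x$ consists of germs of elements of $\Gamma$, and it equals $\Gamma$ by (ii).

*The C\*-algebra is not simple.* By (i), one of $a,b,c$ has trivial germ at each $y\ne x$. So $x\notin C$, and every $H\in\mathcal X(x)$ contains a generator. By invariance of $\mathcal X(x)$, every point of $\Gamma/H$ is fixed by a generator.

The projection $(1+s)/2$ dominates the projection onto the span of the $s$-fixed points. Hence $a+b+c\ge-1$ on $\ell^2(\Gamma/H)$. In $\ell^2\Gamma$, however, the vector $\xi=2\delta_e-\delta_a-\delta_b-\delta_c$ satisfies
$$\langle(a+b+c)\xi,\xi\rangle=-12<-7=-\|\xi\|^2.$$
So (a) fails, and $J\ne0$.

*The Steinberg algebra is simple over every field.* Suppose that $f\ne0$ has support with empty interior. Since $f$ is locally constant at arrows with Hausdorff source, it vanishes off the orbit of $x$. After multiplying on both sides by indicators of compact open bisections, we may assume $f|_\Gamma\ne0$.

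On the reduction of $G$ to a small cylinder $V\ni x$, we have $f=\sum_{g\in\Gamma}f(g)1_{U_g}$, where $U_g$ is the set of germs of $g$ and the sum is finite. Choose a longest $w$ with $f(w)\ne0$. Choose $y\in V$, off the orbit of $x$, whose first coordinate different from $o$ is $0\in\Omega_w$. By (ii), the value of $f$ at the germ of $w$ at $y$ is $f(w)\neq0$. This contradiction proves C(1). ∎

### 6.2. Amenable isotropy

For a family $\mathcal Y$ of subgroups of $\Gamma$, let $\mathcal N(\mathcal Y)\subseteq\mathbb C\Gamma$ consist of the functions that sum to zero on every left coset of every member of $\mathcal Y$. For finite $F$, put
$$W_F(\mathcal Y)=\Big(\sum_{H\in\mathcal Y}V_{\langle H\cap F\rangle}\Big)^\perp\subseteq\ell^2\Gamma .$$
Condition (b) says that every $W_F(\mathcal X)$ is zero.

A nonzero $a\in\mathcal N(\mathcal X(x))$ gives a nonzero singular function, as in [H, Theorem F]. Indeed, let $y\in C$ be close enough to $x$. By compactness there is $H\in\mathcal X(x)$ such that, for $g,g'\in\operatorname{supp}a$, the bisections $U_g$ and $U_{g'}$ have the same arrow with source $y$ exactly when $gH=g'H$. Hence
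$$0\ne\sum_g a(g)1_{U_g}\cdot(\psi\circ s)\in J$$
for every $\psi\in C_c(G^0)$ with $\psi(x)=1$ and small enough support. In the ample case we can take $\psi$ to be an indicator function.

By Theorem A, parts C(2) and C(3) therefore follow once we show, in each case, that
$$W_F(\mathcal X)\ne0\ \Longrightarrow\ \mathcal N(\mathcal X)\ne0.\tag{7}$$

For amenable $\Gamma$ this is the usual Følner dimension count. Put $\delta=1-\dim W_F(\mathcal X)<1$, and let $E$ run through a right Følner sequence. The cosets of members of $\mathcal K_F$ that meet $E$ lie in a set of size $(1+o(1))|E|$. Their indicators lie in an invariant subspace of von Neumann dimension $\delta$. So they span a space of linear dimension at most $(\delta+o(1))|E|$. Each of the finitely many infinite groups $\langle H\cap F\rangle$ has only $o(|E|)$ cosets meeting $E$.

So some nonzero function on $E$ sums to zero on every coset of every $\langle H\cap F\rangle$. It lies in $\mathcal N(\mathcal X)$. This proves C(3). ∎

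### 6.3. Self-similar groups

Here a bimodule lemma replaces amenability. Its proof adapts the $\Delta$-methods of Passman for group rings. Bars denote $\ell^2$-closures.

**Lemma 6.1.** *Let $\Gamma_0\trianglelefteq\Gamma$ have finite index, and put $R=\mathbb C\Gamma_0$. If $B_1,B_2\subseteq\mathbb C\Gamma$ are $R$-sub-bimodules, then $\overline{B_1\cap B_2}=\overline{B_1}\cap\overline{B_2}$.*

*Proof.* Let $\mathcal M$ be the von Neumann algebra of $\Gamma_0$.

*Step 1.* Let $I\subseteq R$ be a finitely generated two-sided ideal, with weak closure $z\mathcal M$ for a central projection $z$. We show that $(1-z)r\in R$ for some injective $r\in\mathcal M$.

The projection $z$ is supported on the FC-centre $\Delta$ of $\Gamma_0$. Write the generators of $I$ as $\sum_jt_jd_{ij}$, with $d_{ij}\in\mathbb C\Delta$ and the $t_j$ in distinct cosets of $\Delta$. Then $d_{ij}(1-z)=0$. The sum $k$ of the finitely many conjugates of all the $d_{ij}^*d_{ij}$ is therefore positive and central, with support projection $z$.

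The element $k$ lies in the group algebra of a finitely generated FC-group. That group has a central free abelian subgroup $Z$ of finite index. By Cayley–Hamilton, $k^mq(k)=0$ for some $m$ and some polynomial $q$ over $\mathbb CZ$ with $r=q(0)\neq0$. Then $zq(k)=0$, so $q(k)=(1-z)r$. A nonzero trigonometric polynomial is nonzero almost everywhere, so $r$ is injective.

*Step 2.* Let $B\subseteq(\mathbb C\Gamma)^2$ be a sub-bimodule. Let $\pi$ be the projection onto the summand $gR$ of the second coordinate, for some $g\in\Gamma$. We claim that
$$\overline{B\cap\ker\pi}=\overline B\cap\ker\pi.$$
We may assume that $B$ is finitely generated. This follows from continuity of von Neumann dimension along increasing unions, together with the formula $\dim(V\cap W)=\dim V+\dim W-\dim(V\vee W)$.

Apply Step 1 to the ideal $I=g^{-1}\pi(B)$. Fix $\xi\in\overline B\cap\ker\pi$, and consider the weakly closed right ideal
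$$\mathcal I=\{m\in\mathcal M:\xi m\in\overline{B\cap\ker\pi}\}.$$
For $b\in B$, the $\ell^2$-bounded map $a\mapsto a\,g^{-1}\pi(b)-\pi(a)g^{-1}b$ sends $B$ into $B\cap\ker\pi$. Evaluating it at $\xi$ shows that $I\subseteq\mathcal I$, so $z\in\mathcal I$.

Right multiplication by $(1-z)r\in R$ also sends $B$ into $B\cap\ker\pi$. As $r$ has dense range, $1-z\in\mathcal I$. So $1\in\mathcal I$, which proves the claim.

*Step 3.* Start with $B=\{(a,a-b):a\in B_1,\ b\in B_2\}$, and apply Step 2 successively for each coset $g\Gamma_0$. This gives the lemma. ∎

Call a subgroup $H\le\Gamma$ *$d$-separated* if, for every finitely generated $\Lambda\le\Gamma$ not contained in $H$, the group $H\cap\Lambda$ lies in a proper subgroup of $\Lambda$ of index at most $d$.

**Lemma 6.2.** *Let $F\subseteq\Gamma$ be finite, and let $\mathcal Y$ be a family of $d$-separated subgroups that is invariant under conjugation by $\langle F\rangle$. Then $W_F(\mathcal Y)\subseteq\overline{\mathcal N(\mathcal Y)}$.*

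*Proof.* We induct on $|F|$. By intersecting all subgroups with $\langle F\rangle$ and decomposing over its left cosets, we may assume that $\Gamma=\langle F\rangle$. Then $\Gamma$ has finitely many proper subgroups $M$ of index at most $d$. Their intersection $\Gamma_0$ is normal of finite index.

The family $\mathcal Y$ is the union of the families $\mathcal Y_M=\{H\in\mathcal Y:H\le M\}$ and possibly $\{\Gamma\}$. The assertion is clear for $\{\Gamma\}$, and this also covers $F=\emptyset$. It holds for $\mathcal Y_M$ by induction, because $\mathcal Y_M$ is $M$-invariant, $F\cap M\ne F$, and $W_F(\mathcal Y_M)=W_{F\cap M}(\mathcal Y_M)$.

The spaces $\mathcal N$ of these finitely many families are $\mathbb C\Gamma_0$-bimodules, and their intersection is $\mathcal N(\mathcal Y)$. Lemma 6.1 completes the induction. ∎

*Proof of C(2).* Let the alphabet have $d\ge2$ letters. The groupoid $G$ consists of the germs of the maps $v\zeta\mapsto v'g(\zeta)$ on infinite words, where $v,v'$ are finite words and $g$ belongs to the self-similar group. It is second countable, ample, minimal and effective. By Lemma 6.2, (7) follows if every $H\in\mathcal X(x)$ is $d$-separated.

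The degree $|v'|-|v|$ is a continuous cocycle on $G$, so it vanishes on $H$. Let $\Lambda\le G_x^x$ be finitely generated and not contained in $H$. If the degree is nonzero on $\Lambda$, then $H\cap\Lambda$ lies in a subgroup of index $2$.

Otherwise, the generators of $\Lambda$ are represented by automorphisms of the subtree below a common prefix of $x$. These generate a group $\hat\Lambda$ that maps onto $\Lambda$. Let $\hat H$ be the preimage of $H\cap\Lambda$, and pick $g_0\in\hat\Lambda\setminus\hat H$.

Let $E\subseteq\hat H$ be finite. By the definition of $\mathcal X(x)$, there is a point where all elements of $E$ have trivial germ and $g_0$ does not. So some nearby point $y$ is fixed by $E$ and moved by $g_0$. Take the shortest prefix of $y$ that is not fixed by $\hat\Lambda$. Its stabilizer is a proper subgroup of index at most $d$ that contains $E$.

There are only finitely many such subgroups, so one of them contains all of $\hat H$. It then contains the kernel of $\hat\Lambda\to\Lambda$, and its image is the required subgroup of $\Lambda$. ∎
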